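\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Ind}{\operatorname{Ind}}
\numberwithin{equation}{section}

\begin{document}
\title[Anti-self-dual metrics of small signature]{Simply connected anti-self-dual\\ four-manifolds of small signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
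Taubes proved that a closed oriented four-manifold carries an anti-self-dual metric after enough blow-ups, but his proof does not say how many are needed. We determine the number asymptotically for the homeomorphism type of $j\CP^2$. If $l\geq j+C(\log j)^3$, then some smooth manifold homeomorphic to $j\CP^2\#l\CPb$ is anti-self-dual, whereas $l\leq j$ is impossible. In particular, no inequality of Hitchin-Thorpe type restricts simply connected anti-self-dual manifolds. The metrics live on cyclic branched covers of conformally flat orbifolds. They are highly obstructed, and we are able to construct them because the index of the deformation complex of the quotient does not depend on the cone angle.
\end{abstract}
\maketitle

\section{Introduction}
\label{I}

A metric on an oriented four-manifold or orbifold is \emph{anti-self-dual} if the self-dual part $W^+$ of its Weyl tensor vanishes. Our subject is the following geography problem.

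\begin{definition}
{\em A pair $(j,l)$ of positive integers is \emph{realized} if there is an anti-self-dual metric on some smooth oriented four-manifold homeomorphic to $j\CP^2\#l\CPb$.}
\end{definition}

By the signature formula, an anti-self-dual manifold has $\tau\leq0$, and is locally conformally flat if $\tau=0$. The only closed simply connected conformally flat four-manifold is $S^4$ \cite{Kuiper}. So a realized pair satisfies $l>j$. No further restriction is known. The basic existence result is the following.

\begin{theorem}[Taubes \cite{Taubes}]
If $M$ is a closed oriented smooth four-manifold, then $M\#l\CPb$ admits an anti-self-dual metric for all sufficiently large $l$.
\end{theorem}

Hence there is a least integer $l(j)$ such that $(j,l)$ is realized for every $l\geq l(j)$. Explicit bounds have come from gluing constructions. LeBrun and Singer proved that $l(1)\leq14$ \cite{LS}, and Rollin and Singer lowered this to $10$ \cite{RS}. Connected sums of such pieces \cite{DF,Floer} give $l(j)\leq10j$. To our knowledge, all simply connected examples in the literature with $b^+>0$ and known Betti numbers satisfy $2\chi+3\tau\leq0$, which is to say $l\geq5j+4$.

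There is a reason why gluing does not get near the line $l=j$. An anti-self-dual metric $g$ determines an elliptic complex
\begin{align}
\label{complex}
\Gamma(T^*M)\overset{\K}{\longrightarrow}\Gamma(S^2_0(T^*M))\overset{\D}{\longrightarrow}\Gamma(S^2_0(\Lambda^2_+)),
\end{align}
in which $\K$ is the conformal Killing operator and $\D$ is the linearization of $W^+$. Write $H^i$ for its cohomology and $h^i=\dim H^i$. The metric is \emph{unobstructed} if $H^2=0$. The index is $h^0-h^1+h^2=\frac12(15\chi+29\tau)$, and $h^0\leq15$. Thus if $g$ realizes $(j,l)$, then
\begin{align}
\label{h2}
h^2\geq22j-7l.
\end{align}
So no method that produces unobstructed metrics can go below $l=\frac{22}{7}j$.

To get past this barrier we use the index formula for orbifolds with cone singularities along a surface.

\begin{theorem}[Lock-Viaclovsky \cite{LV}]
\label{LVthm}
Let $g$ be an anti-self-dual orbifold metric on a closed four-manifold $M$, with cone angle $2\pi/k$ along an embedded surface $\Sigma$. Then the index of \eqref{complex} equals
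\begin{align*}
\tfrac12(15\chi(M)+29\tau(M))-4\chi(\Sigma)-4[\Sigma]^2.
\end{align*}
\end{theorem}

The point is that $k$ does not appear. An orbifold can therefore remain unobstructed as $k\to\infty$, while its $k$-fold branched cover has Euler characteristic proportional to $k$. Gluing can then be done on the quotient. Our main result is that $l(j)/j\to1$.

\begin{theorem}
\label{main}
There is a constant $C$ such that
\begin{align*}
j<l(j)\leq j+C(\log j)^3\quad\text{for all }j\geq4.
\end{align*}
\end{theorem}

This follows from a more precise statement. For $q$ prime to $k$, reduce $q$ modulo $k$ so that $0<q<k$, and let $s(q)=s_k(q)$ be the sum of the partial quotients in the regular continued fraction of $k/q$.

\begin{theorem}
\label{precise}
Let $k\geq5$ be odd, let $q$ be prime to $k$, and let $r\geq0$. There are closed simply connected anti-self-dual four-manifolds $M_1$ and $M_2$ with
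\begin{align*}
b^+(M_1)&=k-1,& \tau(M_1)&=-4s(q)-r,\\
b^+(M_2)&=k,& \tau(M_2)&=-2s(q)-4s(2q)-r.
\end{align*}
Their intersection forms are odd if $r\geq1$. The group $\ZZ_k$ acts on each by isometries, and the quotient is an unobstructed anti-self-dual orbifold.
\end{theorem}

\begin{remark}
{\em We do not identify the smooth structures of these manifolds, and we do not claim that they are the standard ones. For each $j$, Theorem \ref{main} leaves $O((\log j)^3)$ values of $l$ undecided.}
\end{remark}

\subsection{The Hitchin-Thorpe line}

Gursky proved that if $b^+>0$, then every conformal class of positive Yamabe constant satisfies $\int|W^+|^2\geq\frac{4\pi^2}{3}(2\chi+3\tau)$ \cite{Gursky}. LeBrun showed that on many simply connected manifolds the infimum of the left side over all conformal classes is smaller than this \cite{LeBrun}. On the manifolds below, the left side actually vanishes while the right side is positive.

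\begin{corollary}
\label{c1}
The pair $(4,20)$, for which $2\chi+3\tau=4$, is realized. Moreover, the ratios $\tau/\chi$ of closed simply connected anti-self-dual four-manifolds are dense in $[-1,0]$.
\end{corollary}

\subsection{Obstructed metrics}

A hyperk\"ahler $K3$ surface is obstructed, with $h^2=5$. The next result shows that simply connected examples can be obstructed for purely topological reasons, and to an arbitrarily high degree.

\begin{corollary}
\label{c2}
There is a sequence of closed simply connected anti-self-dual four-manifolds with $b^+\to\infty$ and $|\tau|=O(\log b^+)$. Every anti-self-dual metric on these manifolds has $h^2\geq15b^+-O(\log b^+)$. In addition, the pair $(12,36)$ is realized, but only by obstructed metrics.
\end{corollary}

\subsection{Related constructions}

Resolving the isolated singularities of a conformally flat orbifold by toric ALE spaces is the method of Rollin and Singer \cite{RS}, following LeBrun and Singer \cite{LS}. Their orbifolds are modeled on $S^2\times\Hy^2$ and have negative orbifold Euler characteristic. We make the Euler characteristic positive by inserting a piece modeled on $\Hy^3\times S^1$, which is also the model for the edge-cone metrics on $S^4$ in \cite{AL}.

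Cyclic covers of large order whose singularities have short resolutions were used by Urz\'ua in the geography of algebraic surfaces \cite{Urzua}. The way the fundamental group is killed is borrowed from Zeeman's twist-spinning \cite{Zeeman}. The use of fine circle patterns to produce hyperbolic links with prescribed large regions follows Purcell and Souto \cite{PS}.

The paper is arranged as follows. Section \ref{tangles} constructs hyperbolic tangles whose boundaries have wide collars. These are used in Section \ref{orbifold} to build a conformally flat orbifold $Q$. In Section \ref{index} we compute the index of $Q$ and deduce that it is unobstructed. Theorem \ref{precise} is proved in Section \ref{covers}, and Theorem \ref{main} and the corollaries in Section \ref{proofs}.

\section{Tangles with wide collars}
\label{tangles}

\begin{proposition}
\label{collar}
Let $k\geq5$, $w>0$ and $c\in\{1,2\}$. There is a compact hyperbolic $3$-orbifold $Y$ with totally geodesic boundary such that:
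\begin{enumerate}
\item the underlying space is $S^3$ with $c$ open balls removed;
\item the singular set has cone angle $2\pi/k$, and consists of two disjoint arcs if $c=1$, or of three disjoint arcs joining the two boundary spheres if $c=2$;
\item $\partial Y$ has an embedded collar of width $w$.
\end{enumerate}
\end{proposition}

Throughout, $n=4$ if $c=1$ and $n=3$ if $c=2$. So each boundary component will be a sphere with $n$ cone points.

\subsection{A polyhedron}

Let $N\geq5$ be odd and put $L=N^2+1$. Take the square grid on a cylinder with vertices $(i,h)$, where $i\in\ZZ/nN$ and $1\leq h\leq L$. Add the diagonals from $(i,h)$ to $(i+1,h+1)$, and call them \emph{marked}.

Attach a \emph{crown} to the row $h=1$ as follows. Add vertices $o_a$ for $a\in\ZZ/n$, and edges $o_{a-1}o_a$. Join $o_a$ to $(aN+i,1)$ for $0\leq i\leq N$, and mark this edge when $i$ is even. If $c=2$, attach a second crown to the row $h=L$ by the same rule. If $c=1$, join one new vertex to all the $(i,L)$, and mark the edges with $i$ even.

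The result is a simplicial triangulation $\T$ of a sphere with $c$ holes. Each triangle has exactly one marked edge, and no marked edge joins two crown vertices.

Fill each hole with an $n$-gon and pass to the dual polyhedron. Truncate all its vertices, and shrink to a point each edge dual to a marked edge. The resulting polyhedron $P$ has three kinds of faces:
\begin{itemize}
\item a \emph{white} face for each vertex of $\T$;
\item a \emph{shaded} triangle for each triangle of $\T$;
\item an $n$-gonal \emph{base} for each hole.
\end{itemize}
Two white faces share an edge when their vertices are joined by an unmarked edge of $\T$. They share only a four-valent vertex when they are joined by a marked edge. No two non-white faces share an edge. Assign the angle $\pi/k$ to the edges between white faces, and $\pi/2$ to all others.

\begin{lemma}
$P$ is realized, with these dihedral angles, by a polyhedron of finite volume in $\Hy^3$. Its ideal vertices are the four-valent ones.
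\end{lemma}

\begin{proof}
The angles at a trivalent vertex are $\pi/2,\pi/2,\pi/k$, and those at a four-valent vertex are right angles. By Andreev's theorem \cite{Andreev} (see also \cite{Vinberg}), it suffices to check the following.
\begin{enumerate}
\item[(a)] Three pairwise adjacent faces with no common vertex have angle sum less than $\pi$.
\item[(b)] If four faces are cyclically adjacent at right angles, then three of them have a common vertex.
\item[(c)] A face perpendicular to two faces which touch only at a four-valent vertex contains that vertex.
\end{enumerate}
Any two white neighbors of a shaded face have a common vertex with it. So do two adjacent white neighbors of a base. Hence the faces in (a) are all white, and $3\pi/k<\pi$. In (b) the faces are alternately white and non-white. No white face is adjacent to two bases, so one of the four faces is shaded, and (b) follows.

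For (c), suppose first that the two faces are white, joined by a marked edge $uv$. They are not both adjacent to a base, and the only shaded faces adjacent to both are the two triangles on $uv$. If instead the two faces are these triangles, then their only common neighbors are $u$ and $v$.
\end{proof}

We will use the standard fact that disjoint faces of such a polyhedron, with no common ideal vertex, lie in ultraparallel planes \cite{Vinberg}.

\subsection{Distance from the base}

Fix a base $F$, lying in a plane $\Pi$. Call the $n$ faces adjacent to $F$ the \emph{walls}, and call the union of all faces other than $F$ and the walls the \emph{roof}.

\begin{lemma}
\label{far}
For fixed $k$, the distance from $\Pi$ to the roof tends to infinity with $N$.
\end{lemma}

\begin{proof}
We adapt the length-area argument of Rodin and Sullivan \cite{RoSu}. The walls are perpendicular to $\Pi$. So the orthogonal projection $\pi$ to $\Pi$ maps the roof, with its ideal vertices, homeomorphically onto $F$.

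The plane of a white roof face $v$ projects to a disc $D_v\subset\Pi$ of radius $r_v$. If $d_v$ is the distance of this plane from $\Pi$, then $\sinh r_v\sinh d_v=1$. We first show that $\max r_v\to0$.

Two of these discs are disjoint if their vertices are not joined in $\T$. Otherwise they are tangent or overlap at angle $\pi/k$. The same alternatives hold for a disc and the half-plane beyond a side of $F$. Since $\cos(\pi/k)\geq1/2$, the concentric discs $\frac12D_v$ of radius $r_v/2$ are disjoint and lie in $F$. The area of $F$ is less than $2\pi$, so
\begin{align}
\label{area}
\sum_v r_v^2\leq8.
\end{align}

Call a set $R$ of white roof faces a \emph{barrier} for $v$ if the following hold. No member of $R$ equals $v$ or is joined to $v$ in $\T$. Further, the component $U$ of $F\setminus\bigcup_{u\in R}\pi(u)$ containing $\pi(v)$ meets $\partial F$ only within two adjacent sides. We claim that then
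\begin{align}
\label{barrier}
\sum_{u\in R}r_u\geq\frac{r_v}{2k}.
\end{align}
The convex set $D_v\cap F$ misses the closed discs $\overline D_u$ for $u\in R$, so it lies in $U$. Reflections in the two adjacent sides generate a dihedral group $\Lambda$ of order $2k$. The set $\Lambda U$ is open and bounded in $\Pi$, and its frontier is covered by the discs $\lambda\overline D_u$ with $\lambda\in\Lambda$ and $u\in R$. So every ray from the center of $D_v$ meets one of these discs.

A point of $F$ is at least as close to the center of $D_u$ as to any $\Lambda$-translate of that center. Hence each $\lambda\overline D_u$ misses $\frac12D_v$. It therefore subtends an angle of at most
\begin{align*}
2\arcsin\frac{\sinh r_u}{\sinh(r_u+r_v/2)}\leq\frac{2\pi r_u}{r_v}
\end{align*}
at the center of $D_v$. These angles add up to at least $2\pi$, which gives \eqref{barrier}.

Now let $R_1,R_2,\dots$ be disjoint barriers for $v$. By \eqref{area}, \eqref{barrier} and the Cauchy-Schwarz inequality,
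\begin{align}
\label{modulus}
r_v^2\sum_s\frac1{|R_s|}\leq32k^2.
\end{align}
Number the rows of the grid starting from the crown of $F$. Suppose that $v$ is a grid vertex in a row $h\leq N^2/2$. For $2\leq s<N/2$, let $R_s$ consist of the grid vertices at $\ell^\infty$-distance $s$ from $v$. This is either a cycle around $v$, or a path with both ends in the first row, less than $N$ columns apart. In the second case the region it cuts off meets at most two consecutive walls. So $R_s$ is a barrier, and $|R_s|\leq8s$.

For any other white roof face $v$, each of the rows $h\leq N^2/2-2$ is a barrier with at most $4N$ members. In both cases the sum in \eqref{modulus} tends to infinity with $N$, uniformly in $v$. Thus $\min d_v\to\infty$.

It remains to treat the non-white roof faces. A shaded face is a triangle with angles $\pi/k,\pi/k,0$. Each of its points is within a distance depending only on $k$ of both infinite sides. At least one of these sides lies in a white roof face, because no marked edge joins two walls. If $c=2$, the second base is a compact triangle of fixed size adjacent to white roof faces. The lemma follows.
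\end{proof}

\subsection{Proof of Proposition \ref{collar}}

Double $P$ along its white faces. The edges between white faces become singular edges with cone angle $2\pi/k$, and they correspond to the unmarked edges of $\T$. The boundary consists of the doubled bases and the doubled shaded triangles.

At each marked edge, the two doubled triangles can be glued to one another in two ways, \emph{straight} or with a \emph{half twist}. Making a choice at every marked edge gives a complete finite-volume orbifold $Y_\infty$. Its geodesic boundary consists of the doubled bases, and it has one torus cusp for each marked edge.

This is the polyhedral decomposition of an augmented link, run backwards; see the appendix by Agol and Thurston in \cite{Lackenby}, or \cite{Purcell}. The underlying space of $Y_\infty$ is obtained from $S^3$ minus $c$ balls by deleting circles. These circles bound disjoint discs, each of which meets the singular set twice. The singular edges connect as follows. If the marked edge $uv$ lies in the triangles $uvx$ and $uvx'$, then the straight gluing joins $ux$ to $ux'$ and $vx$ to $vx'$. The half twist joins $ux$ to $vx'$ and $vx$ to $ux'$.

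First make all gluings straight. The singular set then has $cn/2$ arcs, together with some circles. If $c=2$, we check that all three arcs join the two boundary spheres.

In a crown, the edge $o_{a-1}o_a$ is connected, through the unmarked edges at $o_a$, to the row edge $[(a+1)N,(a+1)N+1]$. The remaining row edges are joined in consecutive pairs. In the grid, the edge $[i,i+1]$ of one row is connected to the edge $[i-1,i]$ of the next. Since $N$ divides $L-1$, the strand leaving a crown edge at one end arrives at a crown edge at the other.

If the two strands at a marked edge belong to different components, and one of these is a circle, then a half twist merges the two components without changing any endpoints. Form the graph whose vertices are the components, with an edge for each marked edge of $\T$. It is connected. Choose a spanning forest in which every tree contains exactly one arc, and use half twists at the edges of this forest. The singular set is now as in (2).

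A geodesic leaving $\partial Y_\infty$ perpendicularly stays in one copy of $P$ until it reaches the roof. By Lemma \ref{far}, we can choose $N$ so that $\partial Y_\infty$ has a collar of width $w+1$.

Finally, perform $1/m$ Dehn filling on every cusp. Twisting along the discs shows that the underlying space becomes $S^3$ minus $c$ balls. The arcs change only by full twists, so (1) and (2) hold.

Apply the hyperbolic Dehn filling theorem for orbifolds \cite{DM} to the double of $Y_\infty$, with mirror-image slopes on the two halves. For large $m$ the filled orbifolds are hyperbolic, and they converge smoothly on compact sets to the double of $Y_\infty$. These structures are determined by the slopes, so they are invariant under the reflection. Hence the filled orbifold $Y$ has totally geodesic boundary, and (3) holds for large $m$. \qed

\section{A conformally flat orbifold}
\label{orbifold}

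From now on $k\geq5$ is odd and $c\in\{1,2\}$.

\subsection{Construction}

A spherical triangle with angles $\pi/k,\pi/k,\pi\gamma$ exists whenever $1-2/k<\gamma<1$. Take $\gamma=1-1/k$, and let $S$ be the double of this triangle. It has two cone points $p_1,p_2$ of angle $2\pi/k$, and a third cone point of angle $2\pi\gamma$. Choose a small $\rho>0$ such that within distance $2\rho$ of the third point the metric is $dr^2+\gamma^2\sin^2r\,d\theta^2$. Let $\Delta=S\setminus\{r<\rho\}$, a disc with two orbifold points.

Define $t_0>0$ by $\cosh t_0=1/\sin\rho$. Let $Y$ be given by Proposition \ref{collar} with $w=t_0+1$, and let $\Sigma_1,\dots,\Sigma_c$ be its boundary components, with hyperbolic metrics $g_i$. Give $S^1$ the metric $\gamma^2d\theta^2$. The products $\Delta\times\Sigma_i$ and $Y\times S^1$ are modeled on $S^2\times\Hy^2$ and $\Hy^3\times S^1$, so both are conformally flat.

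The substitution $\cosh t=1/\sin r$ gives
\begin{align}
\label{match}
dr^2+\gamma^2\sin^2r\,d\theta^2+g_i=\sin^2r\,\big(dt^2+\cosh^2t\,g_i+\gamma^2d\theta^2\big).
\end{align}
The expression in parentheses is the metric of $Y\times S^1$ in the collar of $\Sigma_i$, with $t$ the distance to the boundary. The region $r>\rho$ corresponds to $t<t_0$. Put
\begin{align*}
A_i=\Delta\times\Sigma_i,\qquad B=(Y\setminus\{t<t_0\})\times S^1,\qquad C_i=\Sigma_i\times S^1,
\end{align*}
and glue each $A_i$ to $B$ along $C_i$. By \eqref{match}, the result is a compact conformally flat orbifold $Q$. Fix an orientation and a metric in the conformal class.

The singular set of $Q$ is a union of spheres of cone angle $2\pi/k$. The \emph{horizontal} spheres are the $\{p_\nu\}\times\Sigma_i$. There is also one \emph{vertical} sphere for each singular arc of $Y$. It consists of the annulus $(\text{arc})\times S^1$ and the two discs $\Delta\times\{\text{endpoint}\}$. Horizontal and vertical spheres meet at \emph{crossings}, where the local group is $\ZZ_k\times\ZZ_k$ acting diagonally on $\CC^2$. The topological data are:
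\begin{align}
\label{table}
\begin{array}{c|c|c|c|c}
c&\text{underlying space}&\text{horizontal}&\text{vertical}&\text{crossings}\\ \hline
1&S^4&2&2&8\\
2&S^2\times S^2&4&3&12
\end{array}
\end{align}

In what follows, $\pi_1$ denotes the orbifold fundamental group. Write $\Phi=\pi_1(\Delta)=\ZZ_k*\ZZ_k$, with generators $y_1,y_2$ encircling $p_1,p_2$. Their product $z=y_1y_2$ is the boundary loop, which is the $S^1$ factor of $B$.

\subsection{Infinitesimal deformations}

On an orbifold, the complex \eqref{complex} is formed with sections that are smooth and invariant in uniformizing charts.

\begin{proposition}
\label{h1}
The orbifold $Q$ satisfies $h^1-h^0\leq c$.
\end{proposition}

\begin{proof}
Let $\mathfrak g$ be the sheaf of conformal Killing fields, so that $H^0=H^0(Q;\mathfrak g)$. We first note that $H^1$ injects into $H^1(Q;\mathfrak g)$.

The integral of $|W^+|^2-|W^-|^2$ does not depend on the metric. Its second variation at a conformally flat metric shows that the linearizations of $W^+$ and $W^-$ in any direction $h$ have equal $L^2$ norms. So if $\D h=0$, the whole linearized Weyl tensor vanishes. Then $h$ is locally of the form $\K v$ \cite{GG}, where $v$ can be made invariant by averaging. The differences of the local solutions form a cocycle in $\mathfrak g$, which is trivial only if $h$ is globally in the image of $\K$.

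In degrees $0$ and $1$, the cohomology of $\mathfrak g$ on each of $A_i$, $B$, $C_i$ is that of $\pi_1$ with coefficients in $\so(5,1)$, twisted by the holonomy. Write
\begin{align*}
\RR^{5,1}=\RR^2\oplus\RR\oplus\RR^{2,1},\qquad\RR^3=\RR^2\oplus\RR,\qquad\RR^{3,1}=\RR\oplus\RR^{2,1}.
\end{align*}
Then $\Phi$ acts on $\RR^3$, the group $\pi_1(\Sigma_i)$ acts on $\RR^{2,1}$, and $\pi_1(Y)$ acts on $\RR^{3,1}$. None of them has a nonzero fixed vector there or in the corresponding Lie algebra. All three groups are generated by torsion, so they have no first cohomology with real coefficients. The element $z$ rotates $\RR^2$ through the angle $2\pi\gamma$.

On $A_i$ we decompose $\so(5,1)=\so(3)\oplus\so(2,1)\oplus(\RR^3\otimes\RR^{2,1})$. The K\"unneth formula gives
\begin{align*}
H^0(A_i)=0,\qquad H^1(A_i)=H^1(\Phi;\so(3))\oplus H^1(\Sigma_i;\so(2,1)).
\end{align*}
On $B$ and $C_i$ we use $\so(5,1)=\so(2)\oplus\so(3,1)\oplus(\RR^2\otimes\RR^{3,1})$. The last summand has no cohomology, since $z$ is central and $z-1$ is invertible on it. Hence $H^0(B)=H^0(C_i)=\so(2)$, and
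\begin{align*}
H^1(B)&=H^1(\langle z\rangle;\so(2))\oplus H^1(Y;\so(3,1)),\\
H^1(C_i)&=H^1(\langle z\rangle;\so(2))\oplus H^1(\Sigma_i;\so(3,1)).
\end{align*}
The Mayer-Vietoris sequence now gives
\begin{align*}
\dim H^1(Q;\mathfrak g)-\dim H^0(Q;\mathfrak g)=c-1+\dim E,
\end{align*}
where $E$ is the kernel of $H^1(B)\oplus\bigoplus H^1(A_i)\to\bigoplus H^1(C_i)$. The restriction maps respect the splittings above. We show that $\dim E\leq1$.

Suppose that $v\in H^1(Y;\so(3,1))$ restricts on each $\Sigma_i$ to a class with coefficients in $\so(2,1)$. Reflection in $\Sigma_i$ acts trivially on $\so(2,1)$. So $v$ and its mirror image agree on $\partial Y$, and they extend to a class on the double of $Y$. That class is zero by Weil rigidity \cite{Weil}, applied to a finite manifold cover. Thus $v=0$. Consequently the components of an element of $E$ in $H^1(Y;\so(3,1))$ and in the $H^1(\Sigma_i;\so(2,1))$ all vanish.

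Next, $H^1(\Phi;\so(3))$ has dimension $2+2-3=1$. Varying $\gamma$ gives a path of representations of $\Phi$ along which the trace $1+2\cos2\pi\gamma$ of $z$ has nonzero derivative. So the restriction $H^1(\Phi;\so(3))\to H^1(\langle z\rangle;\so(2))$ is an isomorphism. An element of $E$ is therefore determined by its component in $H^1(\langle z\rangle;\so(2))\subset H^1(B)$, which is one-dimensional.
\end{proof}

\section{The index}
\label{index}

Theorem \ref{LVthm} concerns a smooth singular set. We need to allow crossings, and we will see that their contribution is also independent of $k$.

\begin{proposition}
\label{indexformula}
Let $X$ be a compact oriented conformally flat four-orbifold. Suppose that its singular set is a union of embedded orientable surfaces $F_\alpha$ of cone angle $2\pi/k$, meeting in $m$ crossings with local group $\ZZ_k\times\ZZ_k$. Then
\begin{align*}
\Ind(X)=\frac{15}2\chi(X)-4\sum_\alpha\chi(F_\alpha)+2m,
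\end{align*}
where $\chi$ is the Euler characteristic of the underlying space.
\end{proposition}

\begin{proof}
Put $\beta=1/k$ and $e=\sum\chi(F_\alpha)$. Kawasaki's theorem \cite{Kawasaki} writes the index as a sum of local terms over $X$, over the surfaces, and over the crossings.

The Pontryagin form vanishes, so the first term is
\begin{align}
\label{t1}
\tfrac{15}2\chi_{orb}(X)=\tfrac{15}2\big(\chi(X)-(1-\beta)e+(1-\beta)^2m\big).
\end{align}

The integrand on a surface is computed in \cite[Section 4]{LV}. It is $\frac12(7-15\beta)$ times the Euler form of the tangent bundle, plus a multiple of the Euler form of the normal bundle. The surfaces are totally geodesic and $W=0$, so their normal bundles are flat. Each crossing is a cone point of order $k$ on two of the surfaces. So the surfaces contribute
\begin{align}
\label{t2}
\tfrac12(7-15\beta)\big(e-2(1-\beta)m\big).
\end{align}

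At a crossing, consider a group element $\sigma$ which rotates the two coordinate planes through angles $\theta_1,\theta_2\notin2\pi\ZZ$. It contributes
\begin{align*}
\frac{1}{k^2}\cdot\frac{\operatorname{tr}_{T^*}\sigma-\operatorname{tr}_{S^2_0T^*}\sigma+\operatorname{tr}_{S^2_0\Lambda^2_+}\sigma}{\det(1-\sigma)}.
\end{align*}
Let $u=\cos\theta_1$ and $v=\cos\theta_2$. The denominator is $4(1-u)(1-v)$. The trace on $\Lambda^2_\pm$ is $1+2\cos(\theta_1\pm\theta_2)$, and $S^2_0T^*=\Lambda^2_+\otimes\Lambda^2_-$. So the first two traces are
\begin{align*}
2u+2v\qquad\text{and}\qquad4uv+4u^2+4v^2-3.
\end{align*}
The third is $1+2\cos(\theta_1+\theta_2)+2\cos2(\theta_1+\theta_2)$. Since we sum over $\theta_2$, we may average it under $\theta_2\mapsto-\theta_2$, which gives $1+2uv+2(2u^2-1)(2v^2-1)$. The numerator then becomes
\begin{align*}
8(1-u^2)(1-v^2)-2(1-u)(1-v),
\end{align*}
and the quotient is $2(1+u)(1+v)-\frac12$. The sum of $1+\cos\theta$ over the nontrivial $k$-th roots of unity is $k-2$. Hence the crossings contribute
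\begin{align}
\label{t3}
\big(2(1-2\beta)^2-\tfrac12(1-\beta)^2\big)m.
\end{align}

Add \eqref{t1}, \eqref{t2} and \eqref{t3}. The coefficient of $e$ is $-4$, and that of $m$ is $8\beta(1-\beta)+2(1-2\beta)^2=2$.
\end{proof}

\begin{proposition}
\label{unobs}
The orbifold $Q$ is unobstructed.
\end{proposition}

\begin{proof}
By \eqref{table}, the index is $15-32+16=-1$ if $c=1$, and $30-56+24=-2$ if $c=2$. So $h^2=h^1-h^0-c$, which is at most $0$ by Proposition \ref{h1}.
\end{proof}

\section{Cyclic covers}
\label{covers}

\subsection{Gluing}

The next result is the gluing theorem of \cite{DF,Floer}, which was extended to isolated singularities in \cite{LS,KS}. Our singularities are not isolated, so we include the proof. The argument is the usual one.

\begin{proposition}
\label{glue}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be compact unobstructed anti-self-dual orbifolds, and let $x_i\in X_i$. Suppose that an orientation-reversing linear isometry between the uniformizing tangent spaces at $x_1$ and $x_2$ conjugates the local groups. Then the resulting orbifold connected sum $X_1\#X_2$ admits an unobstructed anti-self-dual metric.
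\end{proposition}

\begin{proof}
Take normal coordinates in a uniformizing chart at $x_i$, with radius $r_i=e^{-s_i}$. Multiplying $g_i$ by $r_i^{-2}$ near $x_i$ gives $X_i\setminus\{x_i\}$ an end which is cylindrical up to an error $O(e^{-2s_i})$. Let $C^{a,\alpha}_\delta$ be the H\"older spaces of this metric, with weight $e^{\delta s_i}$.

We claim that $\D:C^{6,\alpha}_\delta\to C^{4,\alpha}_\delta$ has a bounded right inverse when $0<|\delta|<1$. Since $H^2=0$, the elliptic operator $\D\D^*$ is invertible on the compact orbifold. The operator $G=\D^*(\D\D^*)^{-1}$ is pseudodifferential of order $-2$. In uniformizing charts its kernel is therefore $O(|x-y|^{-2})$, and the first derivatives of the kernel are $O(|x-y|^{-3})$.

A section $f$ of norm one in $C^{4,\alpha}_\delta$ has $|f|_{g_i}\leq Cr_i^{\delta-2}$. Put $h=Gf$. The kernel bounds give $|h|\leq Cr_i^\delta$ if $\delta<0$, and $|h-h(x_i)|\leq Cr_i^\delta$ if $\delta>0$. In the second case, subtract $\K v$ from $h$, where $v$ is a cutoff of the invariant linear vector field with $\K v(x_i)=h(x_i)$. This does not change $\D h$. The system $(\D,\K^*)$ is overdetermined elliptic and $\K^*Gf=0$. So Schauder estimates on dyadic annuli bound the derivatives of $h$, and the claim follows.

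Let $P_1$ and $P_2$ be these right inverses, with $\delta=\frac12$ on $X_1$ and $\delta=-\frac12$ on $X_2$. Join the two ends by $s_1+s_2=2T$, and interpolate between the metrics on $|s_1-T|\leq1$ to get a metric $g_T$. Use the weight which equals $e^{s_1/2}$ on the neck and is constant on either side of it. This weight is at least $1$, and the weighted norm of $W^+(g_T)$ is $O(e^{-3T/2})$.

Split a section $f$ as $f_1+f_2$ by a cutoff on $|s_1-T|\leq1$. Choose functions $\eta_i$ equal to $1$ for $s_i\leq T+1$ and to $0$ for $s_i\geq3T/2$, with derivatives $O(1/T)$. On the support of $\eta_i$, the metric $g_T$ differs from the rescaled $g_i$ by $O(e^{-T})$. Hence
\begin{align*}
\D_{g_T}(\eta_1P_1f_1+\eta_2P_2f_2)=f+O(1/T)\|f\|.
\end{align*}
So $\D_{g_T}$ has a right inverse which is bounded uniformly for large $T$. Because the weight is at least $1$, the nonlinear terms of $W^+$ satisfy a uniform quadratic estimate. The contraction mapping theorem gives an anti-self-dual metric $g$ of class $C^{6,\alpha}$ at which $\D$ is surjective.

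To obtain a smooth metric, take a smooth $g'$ which is $C^6$-close to $g$. The operators $\D_{g'}\D_{g'}^*$ are uniformly invertible, and $W^+(g')$ is arbitrarily small. The implicit function theorem therefore solves $W^+(g'+\D_{g'}^*u)=0$. This equation is elliptic, so $u$ is smooth. Its linearization at the solution is invertible, so the new metric is unobstructed.
\end{proof}

Let $\zeta=e^{2\pi i/k}$. Say that an isolated singular point has \emph{type $q$} if it is modeled, as an oriented orbifold, on $\CC^2/\langle(\zeta,\zeta^q)\rangle$. Its minimal resolution $N_q$ is simply connected and negative definite. The lengths of the exceptional chains satisfy the classical identity \cite{Riem}
\begin{align}
\label{length}
b_2(N_q)+b_2(N_{-q})=s(q).
\end{align}

We use two published facts about $N_q$.
\begin{itemize}
\item It carries a scalar-flat K\"ahler ALE metric which is invariant under the standard torus action. This metric compactifies conformally to an anti-self-dual orbifold $\hat N_q$ with torus symmetry and one singular point \cite{Joyce,CS}.
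\item The conformal compactification of a scalar-flat K\"ahler ALE surface is unobstructed \cite[Theorem 4.2]{LM}; see also \cite{Viaclovsky}.
\end{itemize}
The Fubini-Study metric on $\CPb$ is unobstructed as well \cite{Itoh}. A quotient of an unobstructed orbifold by a finite group of isometries is unobstructed, because its $H^2$ is the invariant part of the original one.

\subsection{The cover}

Orient the singular arcs of $Y$, from $\Sigma_1$ to $\Sigma_2$ if $c=2$, and let $x_\mu$ be their meridians. The first homology of the complement of the arcs is generated by the $x_\mu$. There are no relations if $c=1$, and the only relation is $x_1+x_2+x_3=0$ if $c=2$. By van Kampen's theorem we may define $\varphi:\pi_1(Q)\to\ZZ_k$ as follows:
\begin{align*}
c=1:&\qquad\varphi(y_\nu)=q,&&\varphi(x_1)=\varphi(x_2)=1;\\
c=2:&\qquad\varphi(y_\nu)=2q,&&\varphi(x_1)=\varphi(x_2)=1,\quad\varphi(x_3)=-2.
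\end{align*}
When $c=2$ the same values are used on both copies of $\Delta$. Since $k$ is odd, all these values are units, and so is $\varphi(z)=2\varphi(y_\nu)$.

Let $O\to Q$ be the orbifold cover defined by $\ker\varphi$. It is nonsingular except for one point over each crossing. Near a crossing there are oriented coordinates in which $y_\nu$ acts by $(\zeta,1)$ and $x_\mu$ by $(1,\zeta^\epsilon)$, where $\epsilon=\pm1$. The point above the crossing then has type $-\epsilon\varphi(y_\nu)/\varphi(x_\mu)$.

For fixed $\nu$ and $\mu$, the crossings at the two ends of the arc have opposite signs $\epsilon$. So the singular points come in pairs of opposite type. If $c=1$, there are four pairs of type $\pm q$. If $c=2$, there are four pairs of type $\pm2q$ and two pairs of type $\pm q$.

Let $M$ be the smooth manifold obtained by replacing a neighborhood of each singular point of $O$ by the corresponding minimal resolution.

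\begin{lemma}
\label{pi1}
$M$ is simply connected.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset\pi_1(Q)$ be the normal closure of the local groups of $O$. The local group of $Q$ at each crossing is abelian and maps onto $\ZZ_k$. So $\mathcal N$ is also the normal closure of these groups in $\ker\varphi$. By van Kampen's theorem, $\pi_1(M)=\ker\varphi/\mathcal N$. It suffices to show that $\pi_1(Q)/\mathcal N$ has order at most $k$.

We work in this quotient. The group $\pi_1(A_i)=\Phi\times\pi_1(\Sigma_i)$ is generated by $y_1$, $y_2$, and the meridians $x$ of the cone points of $\Sigma_i$. Each $\langle y_\nu,x\rangle$ is the local group of a crossing. It therefore becomes cyclic of order $k$, and is generated by either $y_\nu$ or $x$. Hence the whole image of $\pi_1(A_i)$ is cyclic of order $k$. It is generated by $z$, because $\varphi(z)$ is a unit.

The underlying space of $Y$ is simply connected, and every singular arc reaches the boundary. So $\pi_1(Y)$ is generated by conjugates of the meridians $x$. These meridians have become powers of $z$, which is central in $\pi_1(B)$. Thus the image of $\pi_1(B)$ is also $\langle z\rangle$. The groups $\pi_1(A_i)$ and $\pi_1(B)$ generate $\pi_1(Q)$, and the lemma follows.
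\end{proof}

\subsection{Proof of Theorem \ref{precise}}

By \eqref{table}, the singular set of $Q$ has Euler characteristic $8-8=0$ if $c=1$, and $14-12=2$ if $c=2$. In both cases its complement has Euler characteristic $2$. The cover is totally ramified over the singular set. So the underlying space of $O$ has $\chi=2k$ if $c=1$, and $\chi=2k+2$ if $c=2$.

In the orbifold signature formula for $O$, the curvature integral vanishes by conformal flatness. The contributions of points of opposite type cancel. Hence $\tau(O)=0$. By Lemma \ref{pi1}, $b_1(O)=0$. Therefore $b^\pm(O)=k-1$ if $c=1$, and $b^\pm(O)=k$ if $c=2$.

Resolving the singular points leaves $b^+$ unchanged. By \eqref{length}, it lowers the signature by $4s(q)$ if $c=1$, and by $2s(q)+4s(2q)$ if $c=2$. Put $M_c=M\#r\CPb$. It has the required topology, and it remains to construct the metric.

Consider a crossing of $Q$ over which $O$ has a point of type $q'$. The local group $\ZZ_k\times\ZZ_k$ lies in the standard torus. So its quotient by $\langle(\zeta,\zeta^{q'})\rangle$, which is the deck group $\ZZ_k$, acts on $\hat N_{q'}$. The orbifold $\hat N_{q'}/\ZZ_k$ is unobstructed, and its point at infinity matches the crossing with the orientation reversed.

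Similarly, let $\ZZ_k$ act on $\CPb$ by $\operatorname{diag}(1,1,\zeta)$. A point on the fixed line of $\CPb/\ZZ_k$ matches any singular point of $Q$ other than a crossing.

Now use Proposition \ref{unobs}, and apply Proposition \ref{glue} repeatedly. Attach the appropriate $\hat N_{q'}/\ZZ_k$ at each crossing, and attach $r$ copies of $\CPb/\ZZ_k$ at other singular points. We obtain an unobstructed anti-self-dual orbifold. By construction it is $M_c/\ZZ_k$, and its metric pulls back to a smooth invariant anti-self-dual metric on $M_c$. \qed

\section{Proofs of Theorem \ref{main} and the corollaries}
\label{proofs}

By Freedman's theorem \cite{Freedman}, a closed simply connected smooth four-manifold with odd indefinite intersection form is homeomorphic to $b^+\CP^2\#b^-\CPb$. So it only remains to choose $q$. Much sharper estimates than the next one are known, but it has a short proof.

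\begin{lemma}
\label{cf}
The mean of $s_k(q)$ over the units $q$ modulo $k$ is $O((\log k)^3)$.
\end{lemma}

\begin{proof}
Run the Euclidean algorithm on $k$ and $q$, with partial quotients $a_i$ and remainders $v_{-1}=k$, $v_0=q,\dots$ Set $u_{-1}=0$, $u_0=1$ and $u_i=a_iu_{i-1}+u_{i-2}$. Then $v_i\equiv\pm u_iq \pmod k$, and
\begin{align*}
k=u_iv_{i-1}+u_{i-1}v_i\geq a_iu_{i-1}v_{i-1}.
\end{align*}
Hence $s(q)\leq\sum k/(uv)$, where the sum is over $1\leq u,v<k$ with $v\equiv\pm uq \pmod k$.

Fix $u$ and $v$, and let $d=\gcd(u,k)$. The congruence has at most $2d$ solutions $q$, and it has none unless $d$ divides $v$. So, with $\phi$ denoting Euler's function,
\begin{align*}
\sum_qs(q)\leq2k(1+\log k)^2\sum_{d\mid k}\frac1d\leq\frac{2k^2}{\phi(k)}(1+\log k)^2.
\end{align*}
Divide by $\phi(k)$, and use $k/\phi(k)=O(\log\log k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound was explained in the Introduction. For the upper bound, take $k=j+1$ and $c=1$ if $j$ is even. Take $k=j$ and $c=2$ if $j$ is odd. Multiplication by $2$ permutes the units modulo $k$. So by Lemma \ref{cf} there is a unit $q$ with $s(q)+s(2q)=O((\log k)^3)$. Theorem \ref{precise}, with $r\geq1$, then realizes $(j,l)$ for every $l>j+4s(q)+4s(2q)$.
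\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Take $k=5$, $q=2$ and $r=0$, so that $s(q)=4$. Then $M_1$ has $b^+=4$ and $b^-=20$. Its intersection form is odd, since the resolutions contain spheres of self-intersection $-3$.

For any $x>1$, Theorem \ref{main} realizes $(j,\lfloor xj\rfloor)$ for all large $j$. Along this sequence $\tau/\chi$ tends to $(1-x)/(1+x)$, and these limits fill the interval $(-1,0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Let $k=F_m\geq5$ be an odd Fibonacci number, and let $q=F_{m-1}$. Then $s(q)=m-1=O(\log k)$. With $r=0$, the manifold $M_1$ has $b^+=k-1$ and $\tau=-4(m-1)$. As in \eqref{h2}, every anti-self-dual metric on it satisfies
\begin{align*}
h^2\geq15(k-1)-28(m-1).
\end{align*}
For $k=13$ and $m=7$ we get $(b^+,b^-)=(12,36)$ and $h^2\geq12$. The resolutions again contain spheres of self-intersection $-3$, so the form is odd.
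\end{proof}

\end{document}
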